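\documentclass[10pt,final,journal]{IEEEtran}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\ensuremath{\mathbb{F}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\x}{\ensuremath{\mathbf{x}}}

\begin{document}

\title{Asymptotically Perfect One-Error-Correcting Codes
Over Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Kabatiansky and Panchenko [\emph{Probl. Inf. Transm.} {\bf 24} (1988),
261--272] showed that the Hamming bound for $q$-ary
one-error-correcting codes is asymptotically tight when $q$ is a prime
power. This is here proved for every alphabet: for each fixed
$q\geq 2$, an optimal one-error-correcting code of length $n$ has
$(1-o(1))q^n/((q-1)n+1)$ codewords. The relative error is at most
$2^{-(\log n)^c}$ for some $c=c(q)>0$, which is smaller than the error
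$O(\log\log n/\log n)$ known for prime powers. For prime powers, the
error is further reduced to a negative power of $n$, and the whole
space is partitioned into $(q-1)n+O(n^{0.81})$ one-error-correcting
codes. In particular, an optimal binary one-error-correcting code of
any length $n$ has $2^n/(n+O(n^{0.81}))$ codewords.
\end{abstract}

\section{Introduction}

\IEEEPARstart{L}{et} $G$ be an alphabet of $q\geq 2$ symbols. The
elements of $G^n$ are \emph{words} of length $n$, and a set of such
words is a $q$-ary \emph{code}. The (Hamming) \emph{distance} of two
words counts the coordinates where they have different symbols. A code
is \emph{one-error-correcting} if any two of its words are at distance
at least $3$. The largest size of such a code is denoted by
$A_q(n,3)$, and a code of that size is \emph{optimal}.

The balls of radius $1$ around the words of a one-error-correcting
code are disjoint, and each has $(q-1)n+1$ elements. For an optimal
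code, they fill the proportion
\[
\Delta_q(n)=\frac{((q-1)n+1)A_q(n,3)}{q^n}
\]
of the space, called the \emph{packing density}. The inequality
$\Delta_q(n)\leq 1$ is the \emph{Hamming bound}, and a code that
attains it is \emph{perfect}. We also consider the least number
$\chi_q(n)$ of one-error-correcting codes into which $G^n$ can be
partitioned. The words of a ball must go into different codes, so
$\chi_q(n)\geq (q-1)n+1$.

If $q$ is a prime power, then Hamming codes show that $\Delta_q(n)=1$
for $n=(q^m-1)/(q-1)$. In the binary case, the optimal size is also
known for the three lengths just below $2^m-1$, by a theorem of Best
and Brouwer \cite{BB77}; the structure of the optimal codes of lengths
$2^m-4$ and $2^m-3$ was studied by Krotov, \"Osterg{\aa}rd, and
Pottonen \cite{KOP11}. For general lengths, however, shortened Hamming
codes have density as low as about $1/q$. The basic result for all
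lengths is due to Kabatiansky and Panchenko \cite{KP88}: if $q$ is a
prime power, then
\begin{equation}
\label{eq:kp}
\Delta_q(n)=1-O\!\left(\frac{\log\log n}{\log n}\right).
\end{equation}
Building on that work, \"Osterg{\aa}rd \cite{O04} proved that
$\chi_2(n)/n\to 1$.

The proof of (\ref{eq:kp}) starts from perfect codes over the given
alphabet. If $q$ is not a prime power, then no nontrivial perfect code
is known, and whether one exists is an old open problem. The main aim
of the current work is to settle the asymptotic form of that problem.
We prove that for \emph{every} $q\geq 2$ there is a constant $c>0$
such that
\begin{equation}
\label{eq:main}
\Delta_q(n)\geq 1-2^{-(\log n)^c}
\end{equation}
for all large $n$. This determines $A_q(n,3)$ asymptotically for every
alphabet. The existence of exactly perfect codes is not decided here.

In Section~\ref{sect:loc}, the problem is reduced to the construction
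of certain check functions, called locators. Prime powers are treated
in Section~\ref{sect:pp}, where the error term in (\ref{eq:kp}) is
replaced by $O(n^{-19/99})$ and it is shown that
$\chi_q(n)=(q-1)n+O(n^{80/99})$. Locators for the other alphabets are
constructed in Section~\ref{sect:con} and analyzed in
Section~\ref{sect:prop}. Finally, (\ref{eq:main}) is deduced in
Section~\ref{sect:final}.

Throughout, $q$ is fixed, and implied constants depend only on $q$.
Logarithms are to base $2$. We write $[N]=\{0,1,\ldots,N-1\}$ and
identify this set with $\Z_N$ when convenient.

\section{Locators and Codes}
\label{sect:loc}

Let $G$ be an abelian group of order $q$, and let $I$ be a finite set
of coordinates. A \emph{move} $(v,j,j')$, where $v\in G\setminus\{0\}$
and $j,j'\in I$ are distinct, changes a word $\x\in G^I$ by adding $v$
to $x_j$ and subtracting $v$ from $x_{j'}$. We call $v$ the
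\emph{type} of the move. Two distinct words with the same sum of
symbols are at distance at most $2$ exactly when they differ by a
move.

A function on $G^I$ \emph{separates} the word $\x$ if every move
applied to $\x$ changes the value of the function. An
$(N,T,\varepsilon)$ \emph{locator} over $G$ is a function on $G^I$,
with $|I|=N$, that takes at most $T$ values and separates at least a
proportion $1-\varepsilon$ of the words. The goal is to have $T$ close
to $N$ and $\varepsilon$ close to $0$. The next lemma imitates the
echelon form of the parity check matrix of a Hamming code.

\begin{lemma}
\label{lem:code}
Suppose that there is an\/ $(N_i,q^{s-i}T,\varepsilon)$ locator over\/
$G$ for each\/ $1\leq i\leq s$, and let\/ $n\leq N_1+\cdots+N_s$. Then
\[
A_q(n,3)\geq (1-s\varepsilon)\frac{q^n}{q^sT}.
\]
If\/ $\varepsilon=0$, then also\/ $\chi_q(n)\leq q^sT$.
\end{lemma}

\begin{IEEEproof}
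First let $n=N_1+\cdots+N_s$, and write $\x=(\x_1,\ldots,\x_s)$ with
$\x_i\in G^{N_i}$. Regard the $i$th locator $\Lambda_i$ as a map into
$G^{s-i}\times\Z_T$, let $\sigma$ denote the sum of the symbols of a
word, and put
\[
\Phi(\x)=\sum_{i=1}^s
(\underbrace{0,\ldots,0}_{i-1},\sigma(\x_i),\Lambda_i(\x_i))
\in G^s\times\Z_T.
\]
Let $X$ consist of the words for which every $\x_i$ is separated by
$\Lambda_i$. Then $|X|\geq(1-s\varepsilon)q^n$.

Suppose that distinct $\x,\x'\in X$ are at distance at most $2$ and
have $\Phi(\x)=\Phi(\x')$. Take the least $i$ with $\x_i\neq\x'_i$.
The $i$th coordinate of $\Phi$ depends only on $\x_1,\ldots,\x_i$, so
$\sigma(\x_i)=\sigma(\x'_i)$. Hence $\x_i$ and $\x'_i$ differ by a
move, and all other parts coincide. But then
$\Lambda_i(\x_i)=\Lambda_i(\x'_i)$, a contradiction. So $\Phi$
partitions $X$ into at most $q^sT$ one-error-correcting codes.

For smaller $n$, fix the surplus coordinates to values for which at
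least a proportion $1-s\varepsilon$ of the words lie in $X$, and
delete these coordinates.
\end{IEEEproof}

\section{Prime Power Alphabets}
\label{sect:pp}

The only outside result that we need is the following consequence of a
theorem of Baker, Harman, and Pintz \cite{BHP01}.

\begin{theorem}
\label{thm:bhp}
The least prime that is at least\/ $X$ is\/ $X+O(X^{0.525})$.
\end{theorem}

As in \cite{KP88} and in product constructions such as \cite{P84}, we
compute syndromes of short subwords and feed them into an outer code.
The new point is that only a part of each syndrome is used for finding
the erroneous subword. The size of that part can be chosen almost
freely, and this gives fine control over the length.

\begin{lemma}
\label{lem:field}
Let\/ $F$ be a fixed finite field. For all large\/ $N$, there is an\/
$(N,N+O(N^{80/99}),0)$ locator over\/ $F$.
\end{lemma}

\begin{IEEEproof}
Put $\eta=N^{-19/99}$. Take vector spaces $W\subset V$ over $F$ with
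$|V|=\Theta(N^{59/99})$ and $|W|=\Theta(N^{39/99})$. The number of
cosets of $W$ is $D=\Theta(N^{20/99})$. Let $P$ be the least prime
that is at least $N/(|V|-|W|)$. Then $P=\Theta(N^{40/99})$, and
Theorem~\ref{thm:bhp} gives $P|V|=N(1+O(\eta))$.

Split each coset of $W$ into $\lfloor P/D\rfloor$ parts of size at
most
\[
B=\left\lceil\frac{|W|}{\lfloor P/D\rfloor}\right\rceil
=\frac{|V|}{P}(1+O(\eta)).
\]
The estimate holds because $P/D=\Theta(N^{20/99})$ and
$|V|/P=\Theta(1/\eta)$. There are at most $P$ parts in all. By
numbering the parts, and the elements within each part, we get an
injection $(u,w):V\to\F_P\times\Z_B$ such that
\begin{equation}
\label{eq:coset}
u(h)=u(h')\quad\Longrightarrow\quad h-h'\in W.
\end{equation}

Let $I=\F_P\times(V\setminus W)$, so that $|I|\geq N$. For $\x\in F^I$
and $b\in\F_P$, put $h_b=\sum_{\alpha}x_{b,\alpha}\,\alpha\in V$, and
define
\[
\Lambda(\x)=\Bigl(\sum_b w(h_b),\ \sum_b u(h_b),\
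\sum_b b\,u(h_b)\Bigr).
\]
This function has at most $BP^2=N(1+O(\eta))$ values.

Consider a move $(v,(b,\alpha),(b',\alpha'))$. If $b=b'$, then $h_b$
changes by $v(\alpha-\alpha')\neq 0$ and no other syndrome changes, so
one of the first two sums changes. If $b\neq b'$, then $h_b$ and
$h_{b'}$ change by vectors outside $W$. By (\ref{eq:coset}), $u(h_b)$
and $u(h_{b'})$ change by nonzero amounts $\delta$ and $\delta'$. We
cannot have both $\delta+\delta'=0$ and $b\delta+b'\delta'=0$, so one
of the last two sums changes. Thus every word is separated. It remains
to restrict $\Lambda$ to the words supported on $N$ given coordinates.
\end{IEEEproof}

\begin{theorem}
\label{thm:pp}
If\/ $q$ is a prime power, then\/ $\chi_q(n)=(q-1)n+O(n^{80/99})$
and\/ $\Delta_q(n)=1-O(n^{-19/99})$.
\end{theorem}

\begin{IEEEproof}
Let $\theta=80/99$. Choose $s$ with $\sqrt n\leq q^s<q\sqrt n$, and put
\[
T=\lceil((q-1)n+Cn^{\theta})/q^s\rceil
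\]
for a constant $C$. Let $T_i=q^{s-i}T$. For large $n$,
Lemma~\ref{lem:field} gives $(N_i,T_i,0)$ locators with
$N_i=T_i-O(T_i^\theta)$. Summing geometric series, we get
\[
\sum_{i=1}^sN_i=\frac{q^sT-T}{q-1}-O((q^sT)^\theta).
\]
As $T=O(\sqrt n)$, this is at least $n$ if $C$ and then $n$ are large
enough. Now Lemma~\ref{lem:code} applies with $\varepsilon=0$ and
$q^sT=(q-1)n+O(n^\theta)$.
\end{IEEEproof}

\begin{corollary}
We have\/ $A_2(n,3)=2^n/(n+O(n^{80/99}))$, and the square of the\/
$n$-cube has chromatic number\/ $n+O(n^{80/99})$.
\end{corollary}

\section{Construction of Locators for Other Alphabets}
\label{sect:con}

We first recall what is known when $q$ is not a prime power, and then
outline the construction before giving its details.

\subsection{Survey of Old Results}

Panchenko \cite{P88} extended the method of \cite{KP88} to every $q$
for which a perfect one-error-correcting code of length $q+1$ exists.
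No such $q$ is known apart from the prime powers, and Golomb and
Posner \cite{GP64} ruled out $q=6$. Further nonexistence results for
perfect codes can be found in \cite{HR11} and, for two errors, in
\cite{B26}.

Without any hypothesis, one can take a prime power $q'>q$ and
intersect a random translate of a $q'$-ary code with a $q$-ary
subspace of words. Together with (\ref{eq:kp}), this gives
\[
\liminf_{n\to\infty}\Delta_q(n)\geq\frac{q-1}{q'-1},
\]
which is $5/6$ for $q=6$. We are not aware of a better earlier bound.
Recently, Yekhanin \cite{Y26} determined the leading term of the
redundancy at distances $4$ and $5$ over every alphabet. Those results
give the size of an optimal code up to a factor $n^{o(1)}$, whereas
the issue at distance $3$ is the constant factor.

\subsection{Construction Approach}

From now on $q$ is not a prime power, and
\[
G=F_1\times\cdots\times F_r,\qquad q_i=|F_i|.
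\]
If $q$ is even, then $F_1$ is the field whose order is the largest
power of $2$ dividing $q$. All other factors are fields of odd prime
order. The components of a word $\x\in G^I$ are denoted by
$\x^i\in F_i^I$. The \emph{level} of a type $v=(v_1,\ldots,v_r)$ is
the largest $t$ with $v_t\neq 0$.

To explain the idea, let $G=\F_2\times\F_3$. A binary and a ternary
locator together detect all moves, but they take about $N^2$ values.
So write each coordinate $j$ as a cyclic string of digits, locate each
digit separately, and \emph{add} the binary locator of digit $l$ to
the ternary locator of digit $l+1$. The resulting checks take about
$N$ values. They detect every move that affects only one component. If
a move $(v,j,j')$ affects both components and is not detected, then
agreement of $j$ and $j'$ in one digit forces agreement in the next.
Staggered checks of this kind are used by Gargano, K\"orner, and
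Vaccaro \cite{GKV94}, with one extra check to start the induction.
That costs nothing in rate, but it would destroy the density.

We shall start the induction without an extra check. An arbitrary
function of the ternary component may be added to a binary locator,
much as an arbitrary function enters Vasil'ev's codes \cite{V62}. Such
terms will be chosen so that, for almost every word and for all moves
of a given type, they cancel the change of the binary locators
somewhere on the cycle. Digits of size $M$ cause a rounding loss
$M^{-\Omega(1)}$ each, so the cancellation has to be achieved with
very few digits. A nonlinear counter makes $(\log M)^{O(1)}$ digits
suffice.

\subsection{Digits and Strands}

Let $L$ and $M$ be integers with $L$ large and
$2^{L/2}\leq M\leq 2^L$. Put $\omega=M^{-1/6}$ and
\[
o_i=L^{8^i},\qquad 1\leq i\leq r+1.
\]
For $2\leq t\leq r$, let $Q_t$ be the least power of $q_t$ with
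$Q_t\geq o_t^4$, and let $g_t=20\,o_tQ_t+1$. As $g_t=O(o_t^5)$, we
have
\begin{equation}
\label{eq:gap}
g_t+2\leq o_{t+1}/4.
\end{equation}
Let $Q=Q_2\cdots Q_r$, which is $L^{O(1)}$. Let $k$ be a multiple of
$o_{r+1}$, to be fixed in Section~\ref{sect:final}; no implied
constant depends on $k$.

The set of coordinates is $I=[M]^k$. The entries $j_1,\ldots,j_k$ of
$j\in I$ are its \emph{digits}, with indices taken modulo $k$. For a
move $(v,j,j')$, digit $l$ \emph{agrees} if $j_l=j'_l$. A function of
$\x$ \emph{reads only} a given set of digits if it is determined by
the sums of the $x_j$ over the classes of coordinates on which those
digits are constant. Such a function is unchanged by every move for
which these digits agree.

We need locators that are linear and short. To get them, we cut each
digit into two halves and join neighboring halves, as in the local
change of base of Dodis, P\u{a}tra\c{s}cu, and Thorup \cite{DPT10}.
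This is done separately for each field $F_i$, and the resulting
sequence of functions is called \emph{strand} $i$. The superscript $i$
is suppressed for the moment.

Put $a_1=\lceil\sqrt M\rceil$, and for $l=1,\ldots,k$ let
\[
b_l=Q\lceil M/(Qa_l)\rceil.
\]
If $l<k$, let $m_l=q_i^{s_l}$ be the least power of $q_i$ that is at
least $b_l\lceil\sqrt M\rceil$, and let
$a_{l+1}=\lfloor m_l/b_l\rfloor$. Then $a_l$ and $b_l$ are
$\Theta(\sqrt M)$, $s_l=\Theta(L)$, and
$M\leq a_lb_l\leq M(1+O(\omega))$. Define
\[
\pi_l(j)=b_l\lfloor j_{l+1}/b_{l+1}\rfloor+(j_l\bmod b_l)
\in[a_{l+1}b_l].
\]
Thus $\pi_{l-1}(j)$ and $\pi_l(j)$ determine $j_l$. Moreover,
$\pi_l(j)\equiv j_l\pmod Q$.

Identify $[q_i]$ with $F_i$, by reduction if $q_i$ is prime, and by
binary expansion and a basis over $\F_2$ otherwise. For
$y\in[q_i^s]$, let $\beta(y)\in F_i^s$ be the base-$q_i$ expansion of
$y$ with the \emph{least} significant place first; the length $s$ will
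be clear from the context. For $l<k$, put
\[
h_l(\x)=\sum_{j\in I}x^i_j\,\beta(\pi_l(j))\in F_i^{s_l}.
\]
For $l=k$, sum the symbols $x^i_j$ over each fiber of $\pi_k$ and
apply the locator of Lemma~\ref{lem:field} to the resulting word of
length $a_1b_k$. This gives a value $h_k(\x)\in[m_k]$, where
$m_k=a_1b_k(1+O(\omega))$.

We call the $h_l$ the \emph{plain values}. Each $h_l$ reads only the
digits $l$ and $l+1$. For a move $(v,j,j')$ with $v_i\neq 0$,
\begin{equation}
\label{eq:plain}
h_l\mbox{ is unchanged}\iff\pi_l(j)=\pi_l(j').
\end{equation}
For $l<k$, this also holds entry by entry: an entry of $h_l$ is
unchanged exactly when $\beta(\pi_l(j))$ and $\beta(\pi_l(j'))$
coincide in that entry.

In the next subsection, some of the $h_l$ with $l<k$ are modified. The
final values, modified or not, are denoted by $H_l$. A vector
$H_l\in F_i^{s_l}$ is regarded as an integer in $[m_l]$ by taking its
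first entry as the \emph{most} significant place. Accordingly, the
first entries of a vector are called its \emph{leading} entries.

Next we bring all values into a common range. For every $l$ we have
$m_l=a_{l+1}b_l(1+O(\omega))$. Let $a'_{l+1}=\lceil m_l/b_l\rceil$ and
\[
\lambda_l=a'_l\lfloor H_l/a'_{l+1}\rfloor+(H_{l-1}\bmod a'_l)
\in[a'_lb_l].
\]
Then $\lambda_l$ is determined by $H_{l-1}$ and $H_l$, and $H_l$ is
determined by $\lambda_l$ and $\lambda_{l+1}$. All the products
$a'_lb_l$, in all strands, are $M(1+O(\omega))$; let $M'$ be the
largest of them. Since $\lambda_l=a'_lb_lH_l/m_l+O(\sqrt M)$, we have
\begin{equation}
\label{eq:real}
\lambda_l/M'=H_l/m_l+O(\omega).
\end{equation}

Restoring the superscripts, we define
$\Lambda=(\Lambda_1,\ldots,\Lambda_k)$ by
\begin{equation}
\label{eq:check}
\Lambda_l=\sum_{i=1}^r\lambda^i_{l+o_i}\bmod M'.
\end{equation}
This function takes at most $(M')^k$ values.

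\subsection{Counters and Masks}

The following lemma cancels the change of a linear function that has
few distinct coefficients.

\begin{lemma}
\label{lem:mask}
Let\/ $v$ have level\/ $t$, let\/ $i<t$, and let\/
$\ell(\x)=\sum_jx^i_j\gamma_j$, where the vectors\/ $\gamma_j$ over\/
$F_i$ take at most\/ $D$ distinct values. There is a random
function\/ $\mu$, depending only on the sums of the\/ $x^t_j$ over
the classes of coordinates with equal\/ $\gamma_j$, with the following
property. For each\/ $\x$, with probability at least\/ $(q_tD)^{-2}$,
no move of type\/ $v$ applied to\/ $\x$ changes\/ $\ell+\mu$.
\end{lemma}

\begin{IEEEproof}
Take an extension field $K$ of $F_t$ with $D\leq|K|\leq q_tD$. Choose
$y_j\in K$ so that $y_j=y_{j'}$ exactly when $\gamma_j=\gamma_{j'}$,
and put $S(\x)=\sum_jx^t_j(y_j,y_j^2)$. The move $(v,j,j')$ adds
\begin{equation}
\label{eq:sidon}
v_t(y_j-y_{j'},\,y_j^2-y_{j'}^2)
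\end{equation}
to $S$. This vector is zero if $\gamma_j=\gamma_{j'}$. Otherwise it is
nonzero and determines $y_j-y_{j'}$ and $y_j+y_{j'}$, and hence, as
$q_t$ is odd, both $\gamma_j$ and $\gamma_{j'}$. So there is a
function $\varphi$ on $K^2$ with $\varphi(0)=0$ that maps
(\ref{eq:sidon}) to $-v_i(\gamma_j-\gamma_{j'})$ for all $j,j'$. Let
$\mu(\x)=\varphi(S(\x)+\xi)$, with $\xi$ uniform in $K^2$. The
required cancellation occurs whenever $\xi=-S(\x)$.
\end{IEEEproof}

We call $\mu$ a \emph{mask} for $\ell$, and say that it is
\emph{active} at $\x$ if $\xi=-S(\x)$.

Divide the indices $1,\ldots,k$ into \emph{sectors} of $o_{r+1}$
consecutive indices. To each sector we assign a type of level at least
$2$, and we speak of the type and the level of the sector. Consider a
sector of type $v$ and level $t$, and write
\[
p=q_t,\qquad Q_t=p^f,\qquad R=pQ_t.
\]
Let $z$ be a middle index of the sector, and let $e=z+g_t$. We call
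$z$ the \emph{start} and $e$ the \emph{end} of the sector. Everything
defined below for this sector involves only indices between $z-o_t$
and $e+1$. By (\ref{eq:gap}), these lie well inside the sector.

A \emph{block} is a class of coordinates with given digits
$j_z,\ldots,j_{e-1}$. For a block $B$, let $\sigma_B\in[p]$ and
$\tau_B\in[Q_t]$ be the integers that represent
\[
\sum_{j\in B}x^t_j\in F_t\quad\mbox{and}\quad
\sum_{j\in B}x^t_j\,\beta(j_e\bmod Q_t)\in F_t^f,
\]
respectively. Put $u_B=\sigma_B+p\tau_B\in\Z_R$. The \emph{counter} of
the sector is
\[
U=\sum_Bu_B\bmod R.
\]
The $u_B$ depend only on $\x^t$ and read only the digits $z,\ldots,e$.

Divide the $20\,o_tQ_t$ indices $z,\ldots,e-2$ into $2Q_t$
\emph{windows} of $10\,o_t$ consecutive indices. There are $Q_t$
residues $\delta\in\Z_R$ with $\delta\equiv v_t\pmod p$, and all of
them are units. Use each of them as the \emph{label} of two windows.

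The sector modifies the plain values in the following four ways. All
random choices, in all sectors, are independent.

\begin{enumerate}
\item[M1)] In strand $t$, the $f$ leading entries of $h^t_z$ are
replaced by the vector that represents $\lfloor U/p\rfloor$, and a
uniformly random element of $F_t$ is added to entry $f+1$. For
$z<l\leq e$, the $f$ leading entries of $h^t_l$ are replaced by those
of the plain value $h^t_{l-1}$.

\item[M2)] Let $\kappa=\lceil\log(2rR)\rceil$. For each $i<t$, a mask
for type $v$ is added to the linear function formed by the $\kappa$
leading entries of $h^i_{z-o_t+o_i}$.

\item[M3)] For each $i<t$, let
$\bar\pi^i_e(j)=Q_t\lfloor\pi^i_e(j)/Q_t\rfloor$. We add to $h^i_e$ a
mask, for type $v$, for the linear function with coefficients
\begin{equation}
\label{eq:gamma}
\gamma_j=\beta(\pi^i_e(j))-\beta(\bar\pi^i_e(j)).
\end{equation}

\item[M4)] Let $i<t$, and let $l$ lie in a window with label $\delta$.
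Note that $\pi^i_l$ is constant on every block. For each entry $\nu$
of $h^i_l$ and each $\alpha\in F_i$, let $U_{\nu,\alpha}$ be the sum
of the $u_B$ over the blocks on which entry $\nu$ of $\beta(\pi^i_l)$
equals $\alpha$. Put
\[
Y_{\nu,\alpha}=(\delta^{-1}U_{\nu,\alpha}+\xi_{\nu,\alpha})\bmod R,
\]
where $\xi_{\nu,\alpha}$ is uniform in $\Z_R$ (and chosen anew for
each $i$ and $l$). Regarding $Y_{\nu,\alpha}\in[R]$ as an integer,
subtract $v_i\sum_\alpha Y_{\nu,\alpha}\,\alpha$ from entry $\nu$ of
$h^i_l$.
\end{enumerate}

Since $f$ and $\kappa$ are $O(\log L)$, all entries referred to exist.
No plain value is modified by more than one rule. This completes the
definition of the $H^i_l$, and thereby of $\Lambda$.

The roles of the rules are as follows. Rules M1 and M2 force an
undetected move to preserve the counter. Rule M4 then cancels the
change of the lower strands on a whole window, which starts the
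induction. The digit $j_e$ is fully recovered only after a complete
round of the cycle, and M3 lets the induction pass it in the meantime.

\section{Properties of the Construction}
\label{sect:prop}

Fix a word $\x$. A window is \emph{clear} if none of its numbers
$Y_{\nu,\alpha}$, for any $i$ and $l$, equals $0$ or $R-1$ at $\x$. A
sector is \emph{good} for $\x$ if entry $f+1$ of $H^t_z(\x)$ equals
$1$, all its masks in M2 and M3 are active at $\x$, and every label is
carried by at least one clear window.

\begin{lemma}
\label{lem:good}
There is an integer\/ $C_0$, depending only on\/ $q$, such that for
large\/ $L$ and every\/ $\x$, each sector is good for\/ $\x$ with
probability at least\/ $L^{-C_0}$, independently of the other sectors.
\end{lemma}

\begin{IEEEproof}
For fixed $\x$, the various conditions depend on disjoint sets of
random choices, so it suffices to consider them one at a time. The
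condition on $H^t_z$ has probability $1/p$. In M2 there are at most
$q^\kappa=L^{O(1)}$ distinct coefficients.

To count the vectors (\ref{eq:gamma}), let $p'$ be the characteristic
of $F_i$, and let $P$ be the least power of $p'$ with $P\geq Q_t$. As
a vector over $\F_{p'}$, $\beta(y)$ is the base-$p'$ expansion of $y$.
Let $0\leq y-\bar y<Q_t$. The lowest $\log_{p'}P$ places of
$\beta(y)-\beta(\bar y)$ can be filled in at most $P$ ways. The other
places hold the difference of the expansions of $\lfloor y/P\rfloor$
and $\lfloor\bar y/P\rfloor$. These integers are equal or consecutive,
so that difference has the form $(1,\ldots,1,0,\ldots,0)$ over
$\F_{p'}$. Hence there are $O(Q_tL)=L^{O(1)}$ distinct coefficients in
M3. By the proof of Lemma~\ref{lem:mask}, all of the at most $2r$
masks are active with probability at least $L^{-O(1)}$.

A window has $O(Lo_t)$ numbers $Y_{\nu,\alpha}$, each uniform in
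$[R]$. Since $Q_t^{1/3}\geq Lo_t$, the window fails to be clear with
probability $O(Lo_t/Q_t)=O(Q_t^{-2/3})$. The probability that both
windows of some label fail is therefore
$O(Q_t\cdot Q_t^{-4/3})$, which is less than $1/2$.
\end{IEEEproof}

\begin{lemma}
\label{lem:counter}
Consider a sector of level\/ $t$, of any type, and a move\/ $(v,j,j')$
with\/ $v_t\neq0$ that leaves\/ $\lfloor U/p\rfloor$ unchanged. Then\/
$U$ is unchanged. If\/ $j$ and\/ $j'$ lie in the same block, then
all\/ $u_B$ are unchanged and\/ $j_e\equiv j'_e\pmod{Q_t}$. If\/
$j\in B$ and\/ $j'\in B'\neq B$, then\/ $u_B$ increases and\/ $u_{B'}$
decreases by the same residue\/ $\delta$, and\/
$\delta\equiv v_t\pmod p$.
\end{lemma}

\begin{IEEEproof}
Modulo $p$, the counter is the sum of all symbols of $\x^t$, which no
move changes. So $U$ is unchanged. Only the blocks of $j$ and $j'$ are
affected by the move. If these coincide, then $u_B$ and hence $\tau_B$
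is unchanged, which means that
$\beta(j_e\bmod Q_t)=\beta(j'_e\bmod Q_t)$. Otherwise the changes of
$u_B$ and $u_{B'}$ add up to zero, and $u_B\equiv\sigma_B\pmod p$
gives the congruence for $\delta$.
\end{IEEEproof}

We can now prove the central property of $\Lambda$.

\begin{theorem}
\label{thm:sep}
Let\/ $L$ be large. If, for every type of level at least\/ $2$, some
sector of that type is good for\/ $\x$, then\/ $\Lambda$ separates\/
$\x$.
\end{theorem}

\begin{IEEEproof}
Suppose that a move $(v,j,j')$ applied to $\x$ leaves $\Lambda$
unchanged, and let $t$ be the level of $v$. We shall derive the
contradiction $j=j'$.

Strand $i$ depends only on the components $\x^i,\ldots,\x^r$, so the
strands $i>t$ are unchanged. The terms added to strand $t$ by M2--M4
depend only on components above $t$, so they are unchanged too. If
$t=1$, then (\ref{eq:check}) shows that all $\lambda^1_l$ are
unchanged. So are then all $H^1_l$ and all $h^1_l$, and
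(\ref{eq:plain}) gives $j=j'$.

Let $t\geq2$. We now let indices run over all integers, with
everything extended periodically. In (\ref{eq:check}), $\lambda^t_n$
occurs together with the values $\lambda^i_{n-o_t+o_i}$, and
$1\leq o_i\leq o_t/2$ for $i<t$. This gives the following rule.

\smallskip
\noindent$(*)$ \emph{If\/ $H^i_l$ is unchanged for all\/ $i<t$ and
all\/ $l$ with\/ $n-o_t\leq l\leq n-o_t/2$, then\/ $\lambda^t_n$ is
unchanged.}
\smallskip

Fix a good sector of type $v$, with start $z_0$, end $e_0$, and
counter $U_0$.

\emph{Step 1: the counter $U_0$ is unchanged.} For $i<t$ and
$l=z_0-o_t+o_i$, the mask in M2 is active, so the $\kappa$ leading
entries of $H^i_l$ are unchanged. Hence $H^i_l/m^i_l$ changes by less
than $2^{-\kappa}\leq1/(2rR)$. As $\Lambda_{z_0-o_t}$ is unchanged,
(\ref{eq:real}) shows that the number
$\zeta=H^t_{z_0}/m^t_{z_0}\in[0,1)$ changes, modulo $1$, by at most
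$1/(2R)+O(\omega)$. This is less than $1/R$, because $R=L^{O(1)}$ and
$\omega\leq2^{-L/12}$.

Let $y=\lfloor U_0(\x)/p\rfloor$. Entry $f+1$ of $H^t_{z_0}(\x)$ is
$1$, so $py+1\leq R\zeta<py+2$ before the move. Since $p\geq3$, we
have $py\leq R\zeta<p(y+1)$ after the move. Thus the $f$ leading
entries of $H^t_{z_0}$ are unchanged, and so is $U_0$ by
Lemma~\ref{lem:counter}.

\emph{Step 2: on some window of the good sector, all $H^i_l$ with
$i<t$ are unchanged.} If $j$ and $j'$ lie in the same block, then the
plain values on the windows and all $u_B$ are unchanged, so any window
will do. Otherwise, let $\delta$ be the residue given by
Lemma~\ref{lem:counter}, and take a clear window with label $\delta$.

Let $l$ be in this window, let $i<t$, and let $\alpha$ and $\alpha'$
be entry $\nu$ of $\beta(\pi^i_l(j))$ and of $\beta(\pi^i_l(j'))$,
respectively. Entry $\nu$ of $h^i_l$ increases by
$v_i(\alpha-\alpha')$. If $\alpha=\alpha'$, then none of the sums in
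M4 that belong to this entry changes. If $\alpha\neq\alpha'$, then
$U_{\nu,\alpha}$ increases and $U_{\nu,\alpha'}$ decreases by
$\delta$. As the window is clear, the integers $Y_{\nu,\alpha}$ and
$Y_{\nu,\alpha'}$ change by exactly $+1$ and $-1$. In both cases, the
term subtracted in M4 increases by $v_i(\alpha-\alpha')$, and the
claim follows.

Let $w$ be the first index of this window, and put $n_0=w+o_t$, so
that $z_0<n_0<e_0$. By $(*)$, $\lambda^t_n$ is unchanged for
$n_0\leq n\leq n_0+9o_t$. We continue by induction. Let $n>n_0+9o_t$,
and assume that $\lambda^t_{n_0},\ldots,\lambda^t_{n-1}$ are
unchanged. Then $H^t_{n_0},\ldots,H^t_{n-2}$ are unchanged. Put
\[
J=\{n_0+1,\ldots,n-3\}.
\]

\emph{Step 3: every digit in $J\setminus\{e_0\}$ agrees, and if
$e_0\in J$, then}
\begin{equation}
\label{eq:almost}
\lfloor j_{e_0}/Q_t\rfloor=\lfloor j'_{e_0}/Q_t\rfloor.
\end{equation}
First note that every sector of level $t$ whose start satisfies
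$z_0\leq z\leq n-2$ has an unchanged counter. For $z=z_0$ this is
Step~1. For $z>z_0$ we have $z>e_0>n_0$, so $H^t_z$ is unchanged and
Lemma~\ref{lem:counter} applies.

Let $n_0\leq l\leq n-3$. Up to unchanged terms, every entry of $h^t_l$
occurs in $H^t_l$ or $H^t_{l+1}$. The only exceptions are the $f$
leading entries when $l$ is the end of a sector of level $t$. By
(\ref{eq:plain}), we get $\pi^t_l(j)=\pi^t_l(j')$, except that at such
an end $e$ we only get
\[
\lfloor\pi^t_e(j)/Q_t\rfloor=\lfloor\pi^t_e(j')/Q_t\rfloor.
\]
Since $Q_t$ divides $b^t_e$, this quotient determines
$\lfloor j_{e+1}/b^t_{e+1}\rfloor$ and
$\lfloor(j_e\bmod b^t_e)/Q_t\rfloor$. It follows that all digits in
$J$ agree, except possibly for the ends $e$ of sectors of level $t$,
where $\lfloor j_e/Q_t\rfloor=\lfloor j'_e/Q_t\rfloor$.

If such an end satisfies $e>e_0$, then the digits $z,\ldots,e-1$ of
its sector lie in $J$ and agree. So $j$ and $j'$ are in the same block
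of that sector. Lemma~\ref{lem:counter} now gives
$j_e\equiv j'_e\pmod{Q_t}$, and digit $e$ agrees as well.

\emph{Step 4: $\lambda^t_n$ is unchanged.} Let $i<t$ and
$n-o_t\leq l\leq n-o_t/2$. By $(*)$, it suffices to show that $H^i_l$
is unchanged. All indices within distance $o_t/4$ of $l$ belong to
$J$.

If $l=e_0-1$, then $H^i_l=h^i_l$. Here $\pi^i_l(j)$ depends on
$j_{e_0}$ only through $\lfloor j_{e_0}/b^i_{e_0}\rfloor$, and $Q_t$
divides $b^i_{e_0}$. So $\pi^i_l(j)=\pi^i_l(j')$ by Step~3, and
$H^i_l$ is unchanged.

If $l=e_0$, then, with the coefficients (\ref{eq:gamma}) and the mask
$\mu$ of M3,
\[
H^i_l=\sum_{u\in I}x^i_u\,\beta(\bar\pi^i_l(u))
+\Bigl(\sum_{u\in I}x^i_u\gamma_u+\mu(\x)\Bigr).
\]
The first sum is unchanged, because
$\bar\pi^i_l(j)=\bar\pi^i_l(j')$ by Step~3. The expression in
parentheses is unchanged, because the mask is active and the move has
type $v$.

For every other $l$, the digits $l$ and $l+1$ agree, so $h^i_l$ is
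unchanged. It remains to consider a modification of $h^i_l$ by a
sector of some level $t'$.
\begin{itemize}
\item If $t'>t$, then the added term depends only on $\x^{t'}$, which
is unchanged.
\item If $t'<t$, then $H^i_l$ reads only digits of that sector within
distance $g_{t'}+2$ of $l$. By (\ref{eq:gap}) these lie in $J$. None
of them is $e_0$, so they all agree.
\item If $t'=t$ and the rule is M2 or M3, then the mask reads only the
digits $l$ and $l+1$.
\item If $t'=t$ and the rule is M4, then the start of the sector
satisfies $z_0\leq z\leq l$, so its counter is unchanged, as noted in
Step~3. Since $\pi^i_l(j)=\pi^i_l(j')$, for each $\nu$ the blocks of
$j$ and $j'$ contribute to the same sum $U_{\nu,\alpha}$. The change
of this sum equals the change of the counter, which is zero. Hence all
$Y_{\nu,\alpha}$ are unchanged.
\end{itemize}

This completes the induction. Step~3 now applies for arbitrarily large
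$n$ and shows that the digits $e_0+1,\ldots,e_0+k$ agree. Thus $j=j'$.
\end{IEEEproof}

\section{Codes Over Arbitrary Alphabets}
\label{sect:final}

It remains to choose the parameters. We first obtain locators of all
large lengths, and then the main result.

\begin{lemma}
\label{lem:all}
There is a constant\/ $c'>0$, depending only on\/ $q$, such that for
all large\/ $N$ there is an\/ $(N,(1+\varepsilon)N,\varepsilon)$
locator over\/ $G$ with\/ $\varepsilon=2^{-(\log N)^{c'}}$.
\end{lemma}

\begin{IEEEproof}
There are $q-q_1$ types of level at least $2$. Use $L^{C_0+1}$ sectors
of each type, with $C_0$ as in Lemma~\ref{lem:good}. The number of
digits is then
\[
k=k(L)=(q-q_1)L^{C_1},\qquad C_1=C_0+1+8^{r+1}.
\]
By Lemma~\ref{lem:good} and Theorem~\ref{thm:sep}, any given word
fails to be separated with probability at most
\[
q(1-L^{-C_0})^{L^{C_0+1}}\leq q2^{-L}.
\]

Given $N$, let $L$ be the least integer with $2^{Lk(L)}\geq N$, and
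let $M=\lceil N^{1/k}\rceil$. Then $M\leq2^L$, and for large $N$ the
minimality of $L$ gives
\[
\log M\geq(L-1)k(L-1)/k(L)\geq L/2.
\]
So the construction applies, and $|I|=M^k\geq N$. Restrict $\Lambda$
to the words supported on $N$ given coordinates. For some outcome of
the random choices, at most a proportion $q2^{-L}$ of these words are
not separated. Since $(M-1)^k<N$, the number of values is at most
\[
(M')^k\leq N(1+O(\omega))^k=N(1+O(k2^{-L/12})).
\]
As $L=\Theta((\log N)^{1/(C_1+1)})$, any positive $c'<1/(C_1+1)$ has
the required property.
\end{IEEEproof}

\begin{theorem}
\label{thm:main}
For every integer\/ $q\geq2$, there is a constant\/ $c>0$ such that,
for all large\/ $n$,
\[
A_q(n,3)\geq\left(1-2^{-(\log n)^c}\right)\frac{q^n}{(q-1)n+1}.
\]
\end{theorem}

\begin{IEEEproof}
For prime powers this follows from Theorem~\ref{thm:pp}. Otherwise,
take $c'<1$ as in Lemma~\ref{lem:all}, choose $0<c<c''<c'$, and put
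$\eta=2^{-(\log n)^{c''}}$. Choose $s$ with
$\sqrt n\leq q^s<q\sqrt n$, and let
\[
T=\left\lceil\frac{(1+3\eta)(q-1)n}{q^s}\right\rceil,\qquad
N_i=\left\lfloor\frac{q^{s-i}T}{1+\eta}\right\rfloor.
\]
For large $n$, we have $N_i\geq\sqrt n/4$ for $1\leq i\leq s$, so
Lemma~\ref{lem:all} provides $(N_i,q^{s-i}T,\eta)$ locators. Moreover,
\[
\sum_{i=1}^sN_i\geq\frac{(1-q^{-s})(1+3\eta)}{1+\eta}\,n-s\geq n,
\]
because $q^{-s}$ and $s/n$ are $o(\eta)$. By Lemma~\ref{lem:code},
\[
A_q(n,3)\geq\frac{(1-s\eta)\,q^n}{(1+3\eta)(q-1)n+q^s}.
\]
Hence $\Delta_q(n)\geq1-O(\eta\log n)$, and the theorem follows since
$c<c''$.
\end{IEEEproof}

\begin{corollary}
For every\/ $q\geq2$, we have\/ $\Delta_q(n)\to1$ as\/ $n\to\infty$,
that is,
\[
A_q(n,3)=(1+o(1))\frac{q^n}{(q-1)n}.
\]
\end{corollary}

\end{document}
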